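\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\tv}{\textsc{tv}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\dist}{dist}

\title{Rapid phase ordering of Ising dynamics in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

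\begin{document}
\maketitle

\begin{abstract}
We study Ising Glauber dynamics started from independent spins that equal $+1$ with probability $p$. For every $d\ge2$ we find $p_0(d)<1$ such that, for all $p>p_0$ and all $\beta>\beta_c(d)$, the dynamics on $\Z^d$ converges to the plus phase faster than any power of time, and the dynamics on the torus of side $n$ reaches the plus phase in time $n^{o(1)}$. Gheissari and Sly (2026) proved this for $d=2$. For $d\ge3$ their result needs large $\beta$ and an unproved quasi-polynomial mixing bound. We also show that the biased start relaxes essentially as fast as the all-plus start, which gives a stretched exponential rate for $d=2$.

The main new ingredient is a weak Poincar\'e inequality for the plus phase, valid down to the critical point. We prove it by shrinking minus droplets with reflections that preserve their energy.
\end{abstract}

\section{Introduction}

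The Ising model on a finite graph at inverse temperature $\beta$ gives $\sigma\in\{\pm1\}^V$ probability proportional to $\exp(\beta\sum_{x\sim y}\sigma_x\sigma_y)$. In its Glauber dynamics, each site is resampled at rate one from its conditional law given its neighbors. On $\Z^d$ with $\beta>\beta_c(d)$ there are distinct plus and minus phases $\pi^+$ and $\pi^-$, and both are stationary. The phase ordering problem asks whether a bias in a disordered initial state is enough to select one of them, and how fast. A version of it appears in Liggett's book \cite[Chapter IV, Open Problem 7]{Lig}. We write $\Rad(p)$ for the law of independent spins that are $+1$ with probability $p$.

At zero temperature, Fontes, Schonmann and Sidoravicius \cite{FSS} proved fixation at plus from $\Rad(p)$ for $p$ near one, in every dimension. At positive temperature there are results on trees \cite{CM} and on random regular graphs (see \cite{LiSly} and its references). On the lattice, Gheissari and Sly \cite{GS} proved rapid phase ordering for $d=2$ and all $\beta>\beta_c$, with a threshold $p_0<1$ that does not depend on $\beta$. For $d\ge3$ they obtained the same conclusion at large $\beta$ under an assumption: the cube with plus boundary conditions should mix in quasi-polynomial time, uniformly in $\beta$.

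Ganguly and Gheissari \cite{GG} have since proved polynomial mixing with plus boundary conditions for $d=2$. For $d\ge3$ the assumption remains open, and the known mixing bounds are exponential in a power of the side length, even at very low temperature \cite{Sug}. For the all-plus start on the torus in $d\ge3$, the best bound we know of for all $\beta>\beta_c$ is the quasi-polynomial one of Gheissari and Sinclair \cite{GhSi}.

Here we prove rapid phase ordering in every dimension and at every $\beta>\beta_c$, with no assumption.

\subsection{Main results}

Let $\Lambda_n=[-n,n]^d\cap\Z^d$ and $\T=(\Z/n\Z)^d$. Let $\pi^+_\T$ be the Ising measure on $\T$ conditioned on $\sum_x\sigma_x\ge0$. Throughout, $\kappa=1/(100d^4)$; we have not optimized this value.

\begin{thm}\label{thm:main}
For every $d\ge2$ there is $p_0(d)<1$ such that the following holds for all $p>p_0$ and all $\beta>\beta_c(d)$.

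\smallskip\noindent\textbf{Finite volume.} There is $c>0$ such that, with probability $1-o(1)$ over $x_0\sim\Rad(p)$, the dynamics on $\T$ satisfies
\[
\|\P_{x_0}(X_t\in\cdot)-\pi^+_\T\|_\tv\le n^{-10}\qquad\text{for all }t\in\big[e^{(\log n)^{1-\kappa}},\,e^{cn^{d-1}}\big].
\]
\textbf{Infinite volume.} For almost every $x_0\sim\Rad(p)$ and all sufficiently large $t$, the dynamics on $\Z^d$ satisfies
\[
\|\P_{x_0}(X_t(\Lambda_t)\in\cdot)-\pi^+(\sigma(\Lambda_t)\in\cdot)\|_\tv\le\exp\big(-(\log t)^{1+\kappa}\big).
\]
\end{thm}

The main step concerns the all-plus start. Let $X_t$, $X_t^+$ and $Y_t$ be the dynamics on $\Z^d$ started from $\Rad(p)$, from all plus, and from $\pi^+$. They use the same clocks and update variables. With $m=\pi^+(\sigma_0)$, set
\[
\psi(t)=\P(X_t^+(0)\ne Y_t(0))=\tfrac12\big(\E X^+_t(0)-m\big),\qquad \Psi(t)=-\log\psi(t).
\]
By monotonicity, $\psi$ is nonincreasing.

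\begin{thm}\label{thm:plus}
For every $d\ge2$ and $\beta>\beta_c(d)$ there is $C_0$ such that
\[
\Psi(t)\ge(\log t)^{1+5\kappa}\qquad\text{whenever }\log t\ge C_0(1+\beta)^{40d^4}.
\]
The constant $C_0$ stays bounded as $\beta\to\infty$.
\end{thm}

The third result says that the disorder in the initial state has almost no effect on the rate. Any improvement of Theorem~\ref{thm:plus} therefore carries over to the biased start.

\begin{thm}\label{thm:transfer}
For all $d\ge2$, $p>p_0(d)$ and $\beta>\beta_c(d)$, as $t\to\infty$,
\[
\P(X_t(0)\ne Y_t(0))\le\exp\big(-\Psi(t/2)^{1-o(1)}\big).
\]
For $d=2$ it follows that there is $\gamma=\gamma(\beta)>0$ such that Theorem~\ref{thm:main} holds with $(\log n)^{1/\gamma}$ in place of $e^{(\log n)^{1-\kappa}}$, and with $\exp(-t^\gamma)$ in place of $\exp(-(\log t)^{1+\kappa})$.
\end{thm}

The two-dimensional statement uses \cite{GG}. It improves the rate $\exp(-\Omega((\log t)^{10}))$ of \cite{GS}.

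\begin{remark}
By monotonicity, the results hold for every initial law that dominates $\Rad(p)$. The Ising measure with external field $h>0$, at any temperature, dominates $\Rad(\tanh h)$, since each edge to the ghost vertex is open with conditional probability at least $\tanh h$. So the strong-field initializations of \cite[Theorem 2]{GS} are covered in all dimensions.
\end{remark}

\begin{remark}
Two things are not proved here. First, the results are expected to hold for all $p>1/2$. Proposition~\ref{prop:induction} only reduces this, for large $\beta$, to a polynomial decay estimate at zero temperature. Second, for $d\ge3$ the true rate should be far faster than ours. Our exponent $1+\kappa$ is smaller than the exponent $10$ in the conditional theorem of \cite{GS}, and we do not prove the mixing bound assumed there.
\end{remark}

\subsection{Proof sketch}

\subsubsection{From the all-plus start to a biased start}

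Suppose that $X_\ell$ and $X_\ell^+$ disagree on a sparse set. A much later time $T$ is influenced only by a box of side $O(T)$. In this box the disagreements form well separated groups, each with little more than $\log T$ sites. Setting such a group to minus in an equilibrium sample changes the law by a factor that is exponential in the size of the group. Any decay of $\psi$ as in Theorem~\ref{thm:plus} beats this factor, so all groups are cured by time $T$.

The idea of curing separated regions independently comes from \cite{GS}, following the zero-temperature scheme of \cite{FSS}. In \cite{GS} a group is cured by waiting for the worst-case mixing time of a box around it. We pay only for the number of its sites, and this is why a weak input suffices. For large $\beta$ the induction starts from the zero-temperature theorem of \cite{FSS}, which keeps $p_0$ independent of $\beta$.

\subsubsection{Shrinking droplets by reflections}

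A minus droplet of side $L$ has probability $e^{-\Theta(L^{d-1})}$. Flipping it site by site along a flat front takes time $e^{\Theta(L^{d-1})}$. To get superpolynomial decay we must gain a power in the second exponent. Near $\beta_c$ there is no fine description of interfaces to help with this.

We use a symmetry instead. Take a horizontal plane just below the top of the droplet, and consider the sites whose spin equals the spin at their mirror image. These sites carry a ferromagnetic Ising model. Flipping one of its FK clusters, together with the mirror image, folds the cap of the droplet inwards. The move preserves the measure, and it is cheap because the cap has small volume. Repeated folds leave a configuration with no large minus cluster. On such configurations, the polynomial spectral gap of FK dynamics \cite{GJ} gives a Poincar\'e inequality with an additive error.

Reflection combined with a spin flip goes back to van Beijeren's proof of interface rigidity \cite{vB}, and cluster moves of this kind are used in simulations \cite{EHMPS,HB}. Our comparison of edge updates with cluster flips follows Ullrich \cite{Ull}. Passing from weak Poincar\'e inequalities to an extremal start, one site at a time, is also a known device \cite{EEGP,GG}; see \cite{GaSt} for a related method on random graphs.

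\section{The multi-scale framework}\label{sec:multi}

In this section we deduce Theorems~\ref{thm:main} and~\ref{thm:transfer} from Theorem~\ref{thm:plus}.

\subsection{Couplings and equilibrium inputs}

Distances are measured in $\ell^\infty$. We write $\pi_\Lambda^+$ for the Ising measure on $\Lambda$ with plus boundary conditions, and extend its configurations by $+1$. All dynamics share their clocks and uniform update variables, so the order between initial and boundary conditions is preserved.

We use the usual bound on the speed of information. If $n\ge20dt$, the probability that some path of $n$ sites ending at $x$ rings in order during a given time interval of length $t$ is at most
\begin{equation}\label{eq:speed}
(2d)^nt^n/n!\le e^{-n}.
\end{equation}
Outside this event, the spin at $x$ at the end of the interval is not affected by anything outside $x+\Lambda_n$.

Consider an Ising model at inverse temperature $J$ with some vertices pinned to $+1$. In the Edwards--Sokal coupling $(\sigma,\omega)$, given $\sigma$, each edge with equal endpoints is open independently with probability $1-e^{-2J}$. A pair in which all open edges have equal endpoints has weight $(e^{2J}-1)^{|\omega|}$. A cluster is \emph{free} if it contains no pinned vertex. Given $\omega$, the free clusters have independent uniform signs. Under $\pi^+$, the law of $\omega$ is the FK measure $\phi$, the finite clusters are the free ones, and $m=\phi(0\leftrightarrow\infty)$. Each edge is open with conditional probability at least $\tanh\beta$, whatever the other edges are. See \cite{Gri}.

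Let $\mathsf G_n$ be the event that one cluster of $\omega$ restricted to $\Lambda_{4n}$ contains every open path in $\Lambda_{4n}$ of diameter at least $n$, and meets every cube of side $n$ in $\Lambda_{4n}$.

\begin{prop}[\cite{Pis,Bod,DGR}]\label{prop:inputs}
For $\beta>\beta_c$ there are $C,c>0$ such that, for all $n$ and all FK boundary conditions $\xi$,
\[
\phi^\xi_{\Lambda_{8n}}(\mathsf G_n^c)\le Ce^{-cn},\qquad
\|\phi^\xi_{\Lambda_{2n}}(\omega(\Lambda_n)\in\cdot)-\phi(\omega(\Lambda_n)\in\cdot)\|_\tv\le Ce^{-cn}.
\]
For all large $\beta$ one can use the same $C$ and $c$.
\end{prop}

For $d\ge3$, the first bound is \cite[Theorem 3.1]{Pis} combined with \cite{Bod}, and the second is in \cite[Section 1.2]{DGR}. For $d=2$, both follow from exponential decay of the dual connectivities. For large $\beta$, both follow from the standard Peierls argument, because closed edges are dominated by independent ones of density $2e^{-2\beta}$. This gives the uniformity.

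If $\mathsf G_j$ holds for all $j\ge n$, the clusters that it singles out are nested, so they lie in an infinite cluster. Hence
\begin{equation}\label{eq:arm}
|\phi^\xi_{\Lambda_{2n}}(0\leftrightarrow\partial\Lambda_n)-m|\le Ce^{-cn},
\end{equation}
and consequently
\begin{equation}\label{eq:decay}
\pi^+_{\Lambda_n}(\sigma_0)-m\le Ce^{-cn},\qquad \Cov_{\pi^+}(\sigma_x,\sigma_y)\le Ce^{-c|x-y|}.
\end{equation}
Except in Section~\ref{sec:proofs}, where $\beta$ is fixed, the constants $C,c,\ell_0,\lambda_0$ depend only on $d$, the constants in Proposition~\ref{prop:inputs}, and a lower bound on $m$. They are therefore uniform over large $\beta$.

\subsection{Curing sparse disagreements}

Set $u(t)=\P(X_t(0)\ne X_t^+(0))$. This is nonincreasing in $p$, and $\P(X_t(0)\ne Y_t(0))\le u(t)+\psi(t)$.

\begin{lemma}\label{lem:step}
There is $\ell_0$ with the following property. Let $\ell\ge\ell_0\vee\beta$ and $s\ge1$ be integers, let $T\ge1$, and put $w=s\ell^{d+3}$. If
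\[
u(\ell)+e^{-\ell}\le w^{-2d}\qquad\text{and}\qquad\Psi(T)\ge s\ell^{d+2},
\]
then $u(\ell+T)\le C(T+s)^{d+1}e^{-s}$.
\end{lemma}

\begin{proof}
Note that $\log w\le\ell$. Put $\ell'=20d\ell$ and $n=\lceil20d(T+s)\rceil$.

\smallskip\noindent\emph{Defects.}
Run two dynamics in $x+\Lambda_{\ell'}$. The first starts from $X_0$ with minus boundary conditions, and the second starts from all plus with plus boundary conditions. Call $x$ a \emph{defect} if they differ at $x$ at time $\ell$. By \eqref{eq:speed}, this has probability at most $w^{-2d}$. The events are independent for sites at mutual distances greater than $2\ell'$. If $x$ is not a defect, then $X_\ell(x)=X^+_\ell(x)\ge Y_\ell(x)$.

For a finite set $K$, let $Y^K$ be the dynamics started at time $\ell$ from $Y_\ell$ with the spins in $K$ set to minus. Let $D$ be the set of defects in $\Lambda_n$. By \eqref{eq:speed},
\begin{equation}\label{eq:XYD}
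X_{\ell+T}(0)\ge Y^D_{\ell+T}(0)\qquad\text{except with probability }e^{-s}.
\end{equation}

Link two sites if their distance is at most $3w$, and let $K_1,K_2,\dots$ be the components of $D$. Suppose that one of them has at least $s(4\ell'+1)^d$ sites. A maximal subset of it with mutual distances greater than $2\ell'$ has at least $s$ sites, and is connected by links of length at most $4w$. It thus contains a connected set of exactly $s$ sites. The number of such sets of size $j$ through a given site is at most $(e(9w)^d)^j$. So this event has probability at most
\begin{equation}\label{eq:biggroup}
|\Lambda_n|\big(e(9w)^dw^{-2d}\big)^s\le|\Lambda_n|e^{-s}.
\end{equation}
Otherwise all components belong to the deterministic family $\mathcal K$ of linked subsets of $\Lambda_n$ with at most $s(4\ell'+1)^d$ sites. The same count gives $|\mathcal K|\le|\Lambda_n|\exp(Cs\ell^{d+1})$.

\smallskip\noindent\emph{One component.}
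Fix $K\in\mathcal K$, and put $\Theta=(1+e^{4d\beta})^{|K|}\le\exp(Cs\ell^{d+1})$. The law of $Y^K_\ell$ is at most $\Theta\pi^+$. Compare $Y^K$ with the dynamics started from all plus at time $\ell$, which lies above $Y$. This gives, for every $x$,
\begin{equation}\label{eq:cure}
\P\big(Y^K_{\ell+T}(x)\ne Y_{\ell+T}(x)\big)\le\Theta\psi(T).
\end{equation}

By FKG, the law of $Y^K_\ell$ dominates $\pi^+(\cdot\mid\sigma_K\equiv-1)$. That measure is stationary for the dynamics with $K$ frozen at minus, so the law of $Y_t^K$ dominates it for all $t\ge\ell$. The function $\mathbf 1\{\sigma_K\equiv-1\}+\sum_{y\in K}\sigma_y$ is increasing. So, if $\dist(x,K)=w$, then FKG and \eqref{eq:decay} give
\[
2\P(Y^K_t(x)\ne Y_t(x))\le m-\pi^+(\sigma_x\mid\sigma_K\equiv-1)\le\Theta\sum_{y\in K}\Cov_{\pi^+}(\sigma_x,\sigma_y)\le C\Theta|K|e^{-cw}.
\]
The first disagreement at $x$ lasts for a unit of time with probability at least $e^{-1}$. Hence the probability of a disagreement at $x$ at some time in $[\ell,\ell+T]$ is at most $C(T+1)\Theta|K|e^{-cw}$.

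Call $K$ \emph{cured} if $Y^K=Y$ at distance exactly $w$ from $K$ throughout $[\ell,\ell+T]$, and $Y^K_{\ell+T}=Y_{\ell+T}$ within distance $w$ of $K$. By the last bound and \eqref{eq:cure}, the probability that some $K\in\mathcal K$ is not cured is at most
\begin{equation}\label{eq:uncured}
|\Lambda_n|(T+1)\exp(Cs\ell^{d+1})\big(e^{-s\ell^{d+2}}+e^{-cs\ell^{d+3}}\big)\le|\Lambda_n|(T+1)e^{-s}.
\end{equation}

\smallskip\noindent\emph{All components.}
If $K_i$ is cured, then $Y^{K_i}=Y$ at all distances at least $w$ from $K_i$, throughout $[\ell,\ell+T]$. Suppose that every $K_i$ is cured. Consider the process that equals $Y^{K_i}$ within distance $w$ of $K_i$, for each $i$, and equals $Y$ elsewhere. On any site and its neighbors it coincides with one of these processes, so it obeys the update rule. It starts from $Y^D_\ell$, so it is $Y^D$. Hence $Y^D_{\ell+T}=Y_{\ell+T}$.

Finally, $u(\ell+T)\le\P(X_{\ell+T}(0)<Y_{\ell+T}(0))+\psi(T)$. Now combine \eqref{eq:XYD}, \eqref{eq:biggroup} and \eqref{eq:uncured}.
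\end{proof}

\subsection{Uniformity in large $\beta$}

The zero-temperature dynamics follows the majority of the neighbors and breaks ties with a fair coin. We use two results about it from \cite[Theorems 1.1 and 1.3]{FSS}.
\begin{itemize}
\item[(Z1)] There is $p_1(d)<1$ such that, from $\Rad(p_1)$, the probability of a minus at the origin at time $t$ is at most $\exp(-t^{1/(2d)})$ for all large $t$.
\item[(Z2)] In $\Lambda_n$ with plus boundary conditions, the all-minus configuration reaches all plus by time $n^{d+1}$ with probability tending to one.
\end{itemize}
An update at inverse temperature $\beta$ acts as a zero-temperature update unless its uniform variable is within $e^{-4\beta}$ of $0$ or $1$. The next lemma uses this in the same way as \cite[Lemma A.1]{GS}.

\begin{lemma}\label{lem:uniform}
Fix $\delta\in(0,1)$. For all large $\beta$ and all $t\ge e^{\delta\beta}/2$, we have $\Psi(t)\ge\beta^{d+3}(\log t)^{1+4\kappa}$.
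\end{lemma}

\begin{proof}
If $\log t\ge\beta^{(d+3)/\kappa}$, this follows from Theorem~\ref{thm:plus}. Otherwise put $n=\lfloor e^{\delta\beta/(2d+2)}\rfloor$. With probability $1-O(n^{2d+1}e^{-4\beta})$, all updates in $\Lambda_n$ up to time $n^{d+1}$ act as zero-temperature updates. By (Z2), all initial conditions in $\Lambda_n$ with plus boundary conditions then coalesce by time $n^{d+1}$ with probability at least $1/2$. Since $t\ge n^{d+2}$, monotonicity and \eqref{eq:decay} give $\psi(t)\le2^{-n}+Ce^{-cn}$. This suffices, because $n$ is exponential in $\beta$ while the claimed bound is polynomial in $\beta$.
\end{proof}

\begin{prop}\label{prop:induction}
Let $\alpha=7d(d+2)/\kappa$. Suppose that, at zero temperature and from $\Rad(p)$, the probability of a minus at the origin at time $t$ is $o(t^{-\alpha})$. Then there is $\beta_0(p,d)$ such that, for all $\beta\ge\beta_0$,
\begin{equation}\label{eq:ubound}
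u(t)\le\exp\big(-(\log t)^{1+2\kappa}\big)\qquad\text{for all large }t.
\end{equation}
\end{prop}

\begin{proof}
Let $\delta=1/(\alpha+d+1)$ and take $\beta$ large. We show by induction on $\lfloor t\rfloor$ that $u(t)\le t^{-\alpha}$ for all $t\ge\beta$. For $\beta\le t\le e^{\delta\beta}$, comparison with zero temperature and \eqref{eq:speed} give
\[
u(t)\le\P(X_t(0)=-1)\le o(t^{-\alpha})+Ct^{d+1}e^{-4\beta}+e^{-t}\le t^{-\alpha}.
\]
For $t>e^{\delta\beta}$, take
\[
\ell=\big\lceil\beta(\log t)^{\kappa/(d+2)}\big\rceil,\qquad s=\big\lceil2(\log t)^{1+2\kappa}\big\rceil,\qquad T=t-\ell.
\]
Then $\beta\le\ell\le t/2$ and $w=s\ell^{d+3}\le\ell^{3(d+2)/\kappa}$. By induction, $u(\ell)+e^{-\ell}\le2\ell^{-\alpha}\le w^{-2d}$. By Lemma~\ref{lem:uniform},
\[
s\ell^{d+2}\le C\beta^{d+2}(\log t)^{1+3\kappa}\le\Psi(t/2)\le\Psi(T).
\]
Lemma~\ref{lem:step} now gives $u(t)\le Ct^{d+1}e^{-s}\le\exp(-(\log t)^{1+2\kappa})\le t^{-\alpha}$.
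\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:transfer}, assuming Theorem~\ref{thm:plus}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $p_1$ from (Z1), let $\beta_0=\beta_0(p_1,d)$, and put $p_0=\max\{p_1,(1+e^{-4d\beta_0})^{-1}\}$. Let $p>p_0$. For $\beta\ge\beta_0$, Proposition~\ref{prop:induction} and monotonicity in $p$ give \eqref{eq:ubound}. For $\beta_c<\beta<\beta_0$, the law $\Rad(p)$ dominates $\pi^+$. So $u\le\psi$, and \eqref{eq:ubound} follows from Theorem~\ref{thm:plus}.

\smallskip\noindent\emph{Infinite volume.}
For a large integer $k$, a union bound over $\Lambda_{3k}$ at time $k$ and \eqref{eq:speed} give
\[
\P\big(X_t(\Lambda_{k+1})\ne Y_t(\Lambda_{k+1})\text{ for some }t\in[k,k+1]\big)\le Ck^d\big(u(k)+\psi(k)+e^{-k}\big).
\]
The right side is at most $\exp(-\frac12(\log k)^{1+2\kappa})$. By Markov's inequality and Borel--Cantelli, the same probability conditioned on $x_0$ is almost surely at most $\exp(-(\log(k+1))^{1+\kappa})$ for all large $k$.

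\smallskip\noindent\emph{Finite volume.}
For every $\beta>\beta_c$,
\[
|\pi^+_\T(\sigma_0)-m|\le Ce^{-cn},\qquad \pi_\T\big(|\textstyle\sum_x\sigma_x|\le2\big)\le Ce^{-cn^{d-1}}.
\]
These are \cite[Theorem 1.4]{GhSi} with \eqref{eq:decay}, and the surface-order large deviation bound of \cite{Pis,Bod}; both are recorded in \cite[Section 3.4]{GS}. Let $Z_t$ be the dynamics on $\T$ started from $\pi^+_\T$. The dynamics that rejects moves to negative magnetization preserves $\pi^+_\T$, and it agrees with $Z_t$ until its first rejection. Hence
\[
\|\P(Z_t\in\cdot)-\pi^+_\T\|_\tv\le Ctn^de^{-cn^{d-1}}.
\]
Let $t_n=e^{(\log n)^{1-\kappa}}$. By \eqref{eq:speed}, the one-site means at time $t_n$ from $\Rad(p)$ and from all plus are the same on $\T$ as on $\Z^d$, up to $Ce^{-cn}$. The all-plus chain on $\T$ lies above both $X$ and $Z$, so
\[
\P(X_{t_n}\ne Z_{t_n})\le n^d\big(u(t_n)+\psi(t_n)+Ce^{-cn}\big)\le n^{-12},
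\]
where we used $(1-\kappa)(1+2\kappa)>1$. With probability at least $1-1/n$ over $x_0$, the conditional probability is at most $n^{-11}$. The two chains stay equal once they meet, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Write $\Psi=\Psi(t/2)$. For large $t$ we have $(\log t)^{1+4\kappa}\le\Psi\le t$. The upper bound holds because the origin is not updated by time $t/2$ with probability $e^{-t/2}$. Fix a small $\epsilon>0$, and take
\[
\ell=\lceil\Psi^\epsilon\rceil,\qquad s=\lfloor\Psi/\ell^{d+2}\rfloor,\qquad T=t-\ell.
\]
Then $w\le\ell^{1+1/\epsilon}$, so by \eqref{eq:ubound} Lemma~\ref{lem:step} applies for large $t$. It gives $u(t)\le\exp(-\Psi^{1-(d+3)\epsilon})$, which proves the first claim.

For $d=2$, the box $\Lambda_n$ with plus boundary conditions has mixing time at most $n^{C}$ \cite[Theorem 1.1]{GG}. By monotonicity and \eqref{eq:decay}, $\psi(t)\le C\exp(-ct/n^C)+Ce^{-cn}$ for every $n$. Taking $n$ to be a small power of $t$ gives $\Psi(t)\ge t^c$. So $u(t)+\psi(t)\le\exp(-t^{2\gamma})$ for some $\gamma\in(0,1/2)$ and all large $t$. Now repeat the previous proof with this bound.
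\end{proof}

\section{Shrinking droplets by reflections}\label{sec:reflect}

In this section we show that the stationary dynamics gets rid of large minus clusters in a time of less than surface order.

\subsection{Scales and regular configurations}

Let $\lambda\ge\lambda_0\vee\beta^2$ be a power of two, with $\lambda_0$ large. Define
\begin{align*}
\text{Droplet side and area:}&\quad L=\lambda^{20d^3},\quad A=L^{d-1};\\
\text{Window:}&\quad R=L^d,\quad W=[-4R,4R)^d\cap\Z^d;\\
\text{Lengths:}&\quad a=L\lambda^{-6},\quad a'=L\lambda^{-7d},\quad \rho=L\lambda^{8d^2};\\
\text{Volumes:}&\quad v=\lambda^2aA=L^d\lambda^{-4},\quad \eta=(a')^d/\lambda=L^d\lambda^{-7d^2-1}.
\end{align*}
Let $r$ be a power of two between $(\log\lambda)^2$ and $2(\log\lambda)^2$. Partition $W$ into dyadic cubes of side $a$, called \emph{cells}, of side $a'$, called \emph{subcells}, and of side $r$, called \emph{tiles}. Events of probability $e^{-CA}$ will be our error terms, and we aim for a time $e^{O(A/\lambda)}$.

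Given $\sigma$, sample the Edwards--Sokal edges. A site is \emph{long} if it is connected to distance $r$. Let $I^\pm$ be the set of long sites in $W$ with spin $\pm1$. Write $n^\pm(B)=|I^\pm\cap B|$ and $M_B=\sum_{x\in B}\sigma_x$. Consider the following properties.
\begin{itemize}
\item[(R1)] For every box $B\subset W$ with sides at most $3\rho$,
\[
\big|m|B|-M_B-2n^-(B)\big|\le\eta,\qquad\big|m|B|+M_B-2n^+(B)\big|\le\eta.
\]
\item[(R2)] The sum of $n^+(Q)\wedge n^-(Q)$ over cells $Q$ is at most $\lambda aA$. The same sum over subcells is at most $\lambda a'A$.
\item[(R3)] The projection of $I^-$ along each coordinate axis has at most $\lambda A$ points.
\end{itemize}
By the Loomis--Whitney inequality, (R3) implies
\begin{equation}\label{eq:LW}
|I^-|\le(\lambda A)^{d/(d-1)}\le\lambda^2L^d.
\end{equation}

\begin{lemma}\label{lem:regular}
Under $\pi^+$, properties (R1)--(R3) hold with probability at least $1-e^{-6A}$.
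\end{lemma}

\begin{proof}
For (R1), it suffices to bound each of $|n^+(B)+n^-(B)-m|B||$ and $|M_B-n^+(B)+n^-(B)|$ by $\eta/2$. For the first, split $B$ into $(5r)^d$ sublattices of spacing $5r$. Reveal one by one whether the sites of a sublattice are long. By \eqref{eq:arm}, each conditional probability is within $Ce^{-cr}\le1/|B|$ of $m$, so Azuma's inequality applies. The second quantity is the absolute value of the sum of the spins in $B$ that are not long. These spins lie in free clusters of at most $(2r+1)^d$ sites, so Hoeffding's inequality applies given $\omega$. In both cases the failure probability is at most
\[
Cr^d\exp\big(-c\eta^2/(r^{2d}\rho^d)\big),\qquad\text{and}\qquad\eta^2/\rho^d=A\lambda^{12d^3-14d^2-2}\ge\lambda A.
\]
A union bound over $B$ shows that (R1) fails with probability at most $e^{-7A}$.

Call the tile $z+[0,r)^d$ \emph{good} if the translate of $\mathsf G_r$ by $z$ holds, and \emph{bad} otherwise. A good tile contains a long site, and all long sites in it and in the adjacent tiles are connected within $z+\Lambda_{4r}$. Thus each good tile has a sign, and adjacent good tiles have the same sign. Among any $A$ tiles there are $cA$ whose boxes $z+\Lambda_{8r}$ are disjoint. By Proposition~\ref{prop:inputs}, the probability of $A$ or more bad tiles is therefore at most $(C|W|e^{-cr})^{cA}\le e^{-7A}$. Except with probability $Ce^{-cR}\le e^{-7A}$, the event $\mathsf G_n$ also holds for all $n\ge2R$. We work outside these two exceptional events.

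Suppose that a cell $Q$ contains $N_Q$ bad tiles. Its good plus tiles are separated from its good minus tiles by bad ones. By the isoperimetric inequality in a cube, one of the two kinds numbers at most $C(a/r)N_Q$. Hence $n^+(Q)\wedge n^-(Q)\le Cr^{d-1}aN_Q$. Summing over cells, and arguing in the same way for subcells, gives (R2).

Consider an axis-parallel row of tiles across $W$. If all its tiles are good, its long sites are joined by an open path in $\Lambda_{8R}$ of diameter at least $2R$. They then lie in the infinite cluster and are plus. So every row that meets $I^-$ contains a bad tile, and each projection of $I^-$ has at most $r^{d-1}A$ points. This gives (R3).
\end{proof}

\begin{definition}
A configuration $\sigma$ is \emph{regular} if, given $\sigma$, properties (R1)--(R3) hold with probability greater than $1/2$. It is \emph{thin} if, given $\sigma$, we have $n^-(\Lambda_R)<v$ with probability at least $1/2$. Let $\cT$ be the set of thin configurations.
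\end{definition}

Both notions depend only on the spins in $\Lambda_{5R}$. If we fix one coin for each edge, then $I^-$ decreases as $\sigma$ increases. So $\cT$ is an increasing event. A regular $\sigma$ admits sets $I^\pm$ satisfying (R1)--(R3), which we call a \emph{witness}. In particular, $M_B\le m|B|+\eta$ for all boxes as in (R1). If $\sigma$ is regular and not thin, it has a witness with $n^-(\Lambda_R)\ge v$.

The measures $\pi^+_{\Lambda_N}$ converge to $\pi^+$. By Lemma~\ref{lem:regular}, we can fix $N\ge10R$ such that $\mu=\pi^+_{\Lambda_N}$ satisfies
\begin{equation}\label{eq:irregular}
\mu(\sigma\text{ is not regular})\le3e^{-6A}.
\end{equation}
None of the bounds below depend on $N$.

\subsection{The cost of flipping part of a cluster}

Write $\sigma^S$ for $\sigma$ flipped on $S$. The Dirichlet form $\cE_\Lambda$ of the dynamics with stationary measure $\pi_\Lambda^+$ satisfies
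\begin{equation}\label{eq:dirichlet}
\sum_{x\in\Lambda}\pi_\Lambda^+\big[(f(\sigma^x)-f(\sigma))^2\big]\le4e^{4d\beta}\cE_\Lambda(f).
\end{equation}
Put $\Gamma=3d|W|e^{4\beta}$, so that $\log\Gamma\le C\sqrt\lambda$. The next lemma is a version of the classical cutwidth bound on canonical paths (compare \cite{BKMP}).

\begin{lemma}\label{lem:flip}
Let $\nu$ be an Ising measure on a finite subgraph of $\Z^d$, at inverse temperature at most $2\beta$, with some vertices pinned to $+1$. Let $(\sigma,\omega)$ be its Edwards--Sokal coupling. On an event $F$, let $S=S(\sigma,\omega)\subset W$ be a subset of a single free cluster, with at most $k$ open edges leaving it. Then
\begin{equation}\label{eq:density}
\P(F,\ \sigma^S=\xi)\le\Gamma^{k+1}\nu(\xi)\qquad\text{for all }\xi.
\end{equation}
If also $|S|\le v$ and $k\le A/\lambda^2$, then for every $f$,
\begin{equation}\label{eq:path}
\E\big[(f(\sigma^S)-f(\sigma))^2;F\big]\le\exp(CA\lambda^{-3/2})\sum_{x\in W\text{ unpinned}}\nu\big[(f(\sigma^x)-f(\sigma))^2\big].
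\end{equation}
\end{lemma}

\begin{proof}
Close the open edges leaving $S$, and call the result $\omega'$. The pair $(\sigma^S,\omega')$ is admissible, and the weight of $(\sigma,\omega)$ is at most $e^{4\beta k}$ times its weight. Suppose we know this pair, the edges that were closed, and one vertex of $S$ (or that $S$ is empty). Then we recover $\omega$. We also recover $S$: it consists of the vertices reached from the marked one by an $\omega$-open path that uses an even number of the closed edges. So each pair has at most $(|W|+1)(2d|W|+1)^k$ preimages. This proves \eqref{eq:density}.

For \eqref{eq:path}, let $j=\lceil v^{1/d}\rceil$. Some translate of the partition of $\Z^d$ into cubes of side $j$ cuts at most $dv/j$ of the edges within $S$. List $S$ cube by cube, in lexicographic order inside each cube. Each initial segment $S_i$ then has at most
\[
k+dv/j+dj^{d-1}\le k+Cv^{1-1/d}\le CA/\lambda^2
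\]
open edges leaving it. By Cauchy--Schwarz,
\[
(f(\sigma^S)-f(\sigma))^2\le v\sum_{i<|S|}g(\sigma^{S_i}),\qquad\text{where }g(\xi)=\sum_{x\in W\text{ unpinned}}(f(\xi^x)-f(\xi))^2.
\]
Now apply \eqref{eq:density} to each $S_i$.
\end{proof}

\subsection{Reflection clusters}

Fix a cell $Q$. Let $\theta$ be the reflection in the horizontal plane that bisects $Q$. This plane has half-integer height, so $\theta$ fixes no site. For $\sigma\sim\mu$, let
\[
G=\{x\text{ above the plane}:\sigma_x=\sigma_{\theta x}\}.
\]
Condition on $G$ and on the spins outside $G\cup\theta G$. An edge $xy$ above the plane and its mirror image contribute $\sigma_x\sigma_y+\sigma_{\theta x}\sigma_{\theta y}$ to the energy. This equals $2\sigma_x\sigma_y$ if both endpoints are in $G$. It vanishes if exactly one is, and it is fixed by the conditioning if neither is. The edges that cross the plane contribute constants. Therefore:
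\begin{quote}
Conditionally, $\sigma|_G$ is an Ising model on $G$ at inverse temperature $2\beta$. Its pinned vertices are the $x\in G$ with $x\notin\Lambda_N$ or $\theta x\notin\Lambda_N$, and they are all plus.
\end{quote}
Only finitely many vertices are unpinned. Let $\omega_Q$ be the Edwards--Sokal edges of this model, and call its clusters \emph{reflection clusters}. To \emph{flip} $S\subset G$ means to flip the spins on $S\cup\theta S$. Given the conditioning and $\omega_Q$, the free reflection clusters have independent uniform signs. Every reflection cluster with sign minus is free.

Let $\cP$ be the set of subcells in the upper half of $Q$. A reflection cluster is \emph{heavy} if it has at least $2\eta$ sites in some $b\in\cP$, and \emph{light} otherwise. Call $Q$ a \emph{minus cell} if $M_Q\le-m|Q|/2$.

\begin{lemma}\label{lem:heavy}
With probability at most $6e^{-6A}$, the configuration $\sigma$ is regular, $Q$ is a minus cell, and no heavy reflection cluster has sign minus.
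\end{lemma}

\begin{proof}
For $b\in\cP$, put
\[
y_b(\sigma)=\frac{M_b+M_{\theta b}}{2|b|}=\frac1{|b|}\sum_{x\in b\cap G}\sigma_x.
\]
Let $\Delta(\sigma)$ be the average over $b\in\cP$ of the distance from $y_b$ to $\{-m,0,m\}$. If $\sigma$ is regular, then by (R1) the distance from $M_b$ to $\{\pm m|b|\}$ is at most $2(n^+(b)\wedge n^-(b))+\eta$, for every subcell $b$. By (R2),
\begin{equation}\label{eq:pure}
\Delta(\sigma)\le2\lambda a'A/a^d+1/\lambda\le3/\lambda\qquad\text{for regular }\sigma.
\end{equation}

Obtain $\tilde\sigma$ from $\sigma$ by flipping each light free reflection cluster independently with probability $m/4$. Lightness does not depend on the signs, so $\tilde\sigma\sim\mu$. By \eqref{eq:irregular}, it suffices to show that, on the event in the statement, $\tilde\sigma$ is irregular with conditional probability at least $1/2$.

Put $\delta=m^2/16$. The average of $y_b(\sigma)$ over $\cP$ is $M_Q/|Q|\le-m/2$. By \eqref{eq:pure}, at least a third of the $b\in\cP$ therefore satisfy $|y_b(\sigma)+m|\le\delta$. Fix such a $b$, and let $z_b$ be the contribution of the light free clusters to $y_b(\sigma)$. All other clusters are plus, so $-1\le z_b\le y_b(\sigma)$. The conditional mean of $y_b(\tilde\sigma)$ is $y_b(\sigma)-\frac m2z_b$, and
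\[
-m+7\delta\le\big(1-\tfrac m2\big)y_b(\sigma)\le y_b(\sigma)-\tfrac m2z_b\le y_b(\sigma)+\tfrac m2\le-7\delta.
\]
So this mean is at distance at least $7\delta$ from $\{-m,0,m\}$.

For every $b\in\cP$, the conditional variance of $y_b(\tilde\sigma)$ is at most
\[
\sum_{\cC\text{ light}}|\cC\cap b|^2/|b|^2\le2\eta/|b|=2/\lambda.
\]
By Markov's inequality, with conditional probability at least $1/2$ the average deviation of $y_b(\tilde\sigma)$ from its mean is at most $2\sqrt{2/\lambda}$. In that case $\Delta(\tilde\sigma)\ge2\delta-2\sqrt{2/\lambda}>3/\lambda$, and $\tilde\sigma$ is irregular by \eqref{eq:pure}.
\end{proof}

\subsection{One fold}

We measure progress by the potential
\[
\Phi(\sigma)=\sum_{b\text{ subcell}}\big(m|b|-M_b-\eta\big)_+.
\]
Each term is nonincreasing in $\sigma$. By (R1) and \eqref{eq:LW}, $\Phi\le2\lambda^2L^d$ on regular configurations. Write $\cE=\cE_{\Lambda_N}$.

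\begin{prop}\label{prop:fold}
Let $\sigma\sim\mu$. On an enlarged probability space there are an event $F$ with $\P(\sigma\notin\cT,\,F^c)\le e^{-5A}$ and a configuration $\sigma'$ such that:
\begin{enumerate}
\item $\Phi(\sigma')\le\Phi(\sigma)-2\eta$ on $F$;
\item $\P(F,\,\sigma'=\xi)\le D\mu(\xi)$ for all $\xi$, where $D=\exp(CA\lambda^{-8d^2-3})$;
\item $\E[(f(\sigma')-f(\sigma))^2;F]\le K\cE(f)$ for all $f$, where $K=\exp(CA\lambda^{-3/2})$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Choosing the plane.}
Let $\sigma$ be regular and not thin, and take a witness with $n^-(\Lambda_R)\ge v$. By (R1), a cell $Q$ that is not a minus cell has $n^-(Q)\le4n^+(Q)$. So (R2) gives
\begin{equation}\label{eq:nonminus}
\sum_{Q\text{ not a minus cell}}n^-(Q)\le4\lambda aA<v.
\end{equation}
Hence some minus cell meets $\Lambda_R$. Each minus cell has $n^-(Q)\ge ma^d/2$, so by \eqref{eq:LW} there are at most $\lambda^{6d+3}$ of them.

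Start from a minus cell that meets $\Lambda_R$. As long as there is a strictly higher minus cell within distance $\rho$, move to it. Since $2\rho\lambda^{6d+3}\le R/2$, we stop at a minus cell $Q=Q(\sigma)\subset\Lambda_{2R}$ with no higher minus cell within distance $\rho$.

Let $B$ be the box of sites above the plane bisecting $Q$ and within distance $\rho$ of $Q$. By (R3), the layer of cells containing $Q$ holds at most $\lambda aA$ sites of $I^-$. The rest of $B$ is covered by \eqref{eq:nonminus}. So $n^-(B)\le5\lambda aA$, and (R1) gives
\begin{equation}\label{eq:cap}
M_B\ge m|B|-10\lambda aA-\eta.
\end{equation}

\smallskip\noindent\emph{Choosing the cluster.}
Sample $\omega_Q$ for every cell $Q$. Let $F_Q$ be the following event, which is determined by $(\sigma,\omega_Q)$:
\begin{itemize}
\item $\sigma$ is regular and not thin, and $Q(\sigma)=Q$;
\item some heavy reflection cluster has sign minus;
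\item flipping any one free reflection cluster that meets $W$ gives a regular configuration.
\end{itemize}
Let $F=\bigcup_QF_Q$. For fixed $Q$ and $x$, flipping the reflection cluster of $x$ whenever it is free preserves $\mu$. So \eqref{eq:irregular}, Lemma~\ref{lem:heavy} and a union bound give $\P(\sigma\notin\cT,F^c)\le C|W|^2e^{-6A}\le e^{-5A}$.

On $F_Q$, let $\cC$ be a heavy reflection cluster with sign minus. Flipping it increases $M_B$ by $2|\cC\cap B|$. The result is regular, so its magnetization in $B$ is at most $m|B|+\eta$. By \eqref{eq:cap},
\[
|\cC\cap B|\le5\lambda aA+\eta\le v.
\]
Consider the sets $\{x\in\cC:\dist(x,Q)\le j\}$ for $0\le j<\rho$. The open edges leaving them form disjoint families, and all lie within $\cC\cap B$. So one of these sets, $S$, has at most
\[
k=dv/\rho=dA\lambda^{-8d^2-4}
\]
open edges leaving it. Also $|S|\le v$ and $S\supset\cC\cap Q$. Put $\sigma'=\sigma^{S\cup\theta S}$.

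\smallskip\noindent\emph{The three properties.}
Choose $b\in\cP$ with $h=|\cC\cap b|\ge2\eta$. Regularity after flipping $\cC$ gives $M_b+2h\le m|b|+\eta$. So the term of $b$ in $\Phi(\sigma)$ is at least $2h-2\eta\ge2\eta$. Passing to $\sigma'$ raises $M_b$ by $2h$, so it lowers this term by at least $2\eta$. No other term increases, because $\sigma'\ge\sigma$. This proves the first property.

For the other two, fix $Q$ and apply Lemma~\ref{lem:flip} to the conditional Ising model on $G$, with the event $F_Q$. Then average over the conditioning and sum over $Q$. From \eqref{eq:density} we get the second property, since $|W|\Gamma^{k+1}\le D$. In \eqref{eq:path}, a single flip in $G$ is a flip of a pair $\{x,\theta x\}$. One spin flip changes the weight by a factor of at most $e^{4d\beta}$. So, by \eqref{eq:dirichlet}, the sum over these pairs of $\mu[(f(\sigma^{\{x,\theta x\}})-f(\sigma))^2]$ is at most $Ce^{8d\beta}\cE(f)$. This gives the third property.
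\end{proof}

\subsection{Reaching a thin configuration}

Let $\tau$ be the hitting time of $\cT$, and put $t_*=e^{2A/\lambda}$.

\begin{prop}\label{prop:hit}
For every $\Lambda\subset\Lambda_R$, the dynamics in $\Lambda$ with plus boundary conditions, started from $\pi_\Lambda^+$, satisfies $\P(\tau>t_*)\le e^{-2A}$.
\end{prop}

\begin{proof}
This dynamics can be coupled above the stationary dynamics in $\Lambda_N$, and $\cT$ is increasing. So it suffices to treat $\Lambda_N$.

Let $f$ take values in $[0,1]$ and vanish on $\cT$. Put $V_j=\mu[f^2;\Phi<2\eta j]$, so that $V_0=0$. On $F$, use $f(\sigma)^2\le2f(\sigma')^2+2(f(\sigma')-f(\sigma))^2$. Proposition~\ref{prop:fold} gives
\[
V_{j+1}\le2DV_j+2K\cE(f)+e^{-5A}.
\]
Regular configurations have $\Phi<2\eta j_*$, where $j_*=\lambda^{7d^2+3}+1$. Moreover $(2D)^{j_*}\le\exp(CA\lambda^{-d^2})$. Iterating, and using \eqref{eq:irregular}, we obtain
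\[
\mu[f^2]\le e^{A/\lambda}\big(\cE(f)+e^{-5A}\big).
\]
Apply this to $f_t(\sigma)=\P_\sigma(\tau>t)$, which satisfies $\frac d{dt}\mu[f_t^2]=-2\cE(f_t)$. We get
\[
\mu[f_{t_*}^2]\le\exp(-2t_*e^{-A/\lambda})+e^{A/\lambda-5A}\le e^{-4A}.
\]
The claim follows by Cauchy--Schwarz.
\end{proof}

\section{Superpolynomial relaxation from the all-plus start}

We keep the scales of Section~\ref{sec:reflect}. Fix any $\Lambda\subset\Lambda_R$, and write $\pi=\pi_\Lambda^+$ and $\cE=\cE_\Lambda$. Let $\phi_\Lambda$ be the associated wired FK measure.

\subsection{Thin configurations}

Guo and Jerrum \cite[Section 4]{GJ} construct a flow of congestion at most $8|E|^2|V|^4$ for the single-edge FK-Ising dynamics on any graph $(V,E)$, at any temperature. The resulting Poincar\'e inequality gives\footnote{To use their bound only on simple graphs, keep the boundary vertices distinct and join each of them to $R$ auxiliary vertices. Given the original edges, the auxiliary edges connect all boundary vertices with probability at least $1/2$. Given that they do, the original edges have law $\phi_\Lambda$. So the marginal law of the original edges is within a factor of two of $\phi_\Lambda$.}
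\begin{equation}\label{eq:GJ}
\Var_{\phi_\Lambda}(g)\le|W|^C\sum_e\phi_\Lambda\big[(g(\omega\cup e)-g(\omega))^2\big]\qquad\text{for all }g.
\end{equation}

\begin{lemma}\label{lem:thin}
For every $f$ with values in $[0,1]$ there is $\bar f\in[0,1]$ such that
\[
\pi\big[(f-\bar f)^2;\cT\big]\le e^{A/\lambda}\cE(f)+e^{-5A}.
\]
\end{lemma}

\begin{proof}
Let $\P$ be the Edwards--Sokal coupling of $\pi$. Call a free cluster \emph{small} if it has fewer than $v$ sites, and \emph{large} otherwise. All sites of a large cluster are long. Define $\P^\oplus$ by drawing $\omega\sim\phi_\Lambda$, giving the small free clusters independent uniform signs, and making all other clusters plus. Put $\bar f=\E^\oplus f$.

Given a thin $\sigma$, with probability at least $1/2$ no large cluster is minus. On that event $\P\le\P^\oplus$. Hence
\begin{equation}\label{eq:thinvar}
\pi[(f-\bar f)^2;\cT]\le2\Var^\oplus(f).
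\end{equation}

Let $g(\omega)=\E^\oplus[f\mid\omega]$. Under $\P^\oplus$, the law of $\sigma$ given $\omega\cup e$ is its law given $\omega$, conditioned on an event of probability at least $1/4$. Indeed, the event says either that the endpoints of $e$ agree, or that they are both plus. So $(g(\omega\cup e)-g(\omega))^2\le4\Var^\oplus(f\mid\omega)$. Let $\cC_x$ be the cluster of $x$. The law of total variance, \eqref{eq:GJ}, and the Efron--Stein inequality for the signs give
\begin{equation}\label{eq:ES}
\Var^\oplus(f)\le|W|^C\sum_{x\in\Lambda}\E^\oplus\big[(f(\sigma^{\cC_x})-f(\sigma))^2;\ \cC_x\text{ is free and small}\big].
\end{equation}

Suppose that $\omega$ has more than $2\lambda^6$ large free clusters. Under $\P$, with conditional probability at least $1/2$, at least half of them are minus. In that case $|I^-|>\lambda^6v=\lambda^2L^d$. This event is decreasing in $\sigma$ for fixed edge coins, and $\pi$ dominates $\pi^+$. So by Lemma~\ref{lem:regular} and \eqref{eq:LW}, such $\omega$ have total probability at most $2e^{-6A}$.

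For all other $\omega$, we have $\P^\oplus\le2^{2\lambda^6}\P$. By Lemma~\ref{lem:flip} with $k=0$ and by \eqref{eq:dirichlet}, each term in \eqref{eq:ES} is thus at most $\exp(CA\lambda^{-3/2})\cE(f)+2e^{-6A}$. Together with \eqref{eq:thinvar}, this proves the lemma.
\end{proof}

\subsection{A weak Poincar\'e inequality}

\begin{prop}\label{prop:wpi}
For every $\Lambda\subset\Lambda_R$ and every $f$ with values in $[0,1]$,
\[
\Var_{\pi_\Lambda^+}(f)\le e^{6A/\lambda}\cE_\Lambda(f)+e^{-A}.
\]
\end{prop}

\begin{proof}
Put $g=f-\bar f$, with $\bar f$ from Lemma~\ref{lem:thin}, and let $M=\lceil2t_*|\Lambda_R|\rceil$. Let $\xi_0,\xi_1,\dots$ be the states of the stationary dynamics after its successive clock rings. This is a stationary chain, and $\E(g(\xi_1)-g(\xi_0))^2\le2\cE(f)$.

By Proposition~\ref{prop:hit} and a Poisson tail bound, some $\xi_i$ with $i\le M$ is thin, except with probability $2e^{-2A}$. When this happens,
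\[
g(\xi_0)^2\le2M\sum_{i<M}\big(g(\xi_{i+1})-g(\xi_i)\big)^2+2\sum_{i\le M}g(\xi_i)^2\mathbf 1\{\xi_i\in\cT\}.
\]
Taking expectations gives
\[
\Var_\pi(f)\le\pi[g^2]\le4M^2\cE(f)+2(M+1)\pi[g^2;\cT]+2e^{-2A}.
\]
Now apply Lemma~\ref{lem:thin}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:plus}}

\begin{proof}[Proof of Theorem~\ref{thm:plus}]
Enumerate $\Lambda_R$ as $x_1,x_2,\dots$, and let $\pi_i$ be the measure on $\{x_1,\dots,x_i\}$ with plus boundary conditions. Thus $\pi_0$ is the point mass at all plus. Let $P^{(i)}_t$ be the semigroup of the dynamics for $\pi_i$, and put $s=Ae^{6A/\lambda}$.

Let $f$ take values in $[0,1]$. The derivative of $\Var_{\pi_i}(P_t^{(i)}f)$ is $-2$ times the Dirichlet form of $P_t^{(i)}f$. So Proposition~\ref{prop:wpi} gives
\[
\Var_{\pi_i}(P^{(i)}_sf)\le e^{-2A}+e^{-A}.
\]
Also $\pi_{i-1}=\pi_i(\cdot\mid\sigma_{x_i}=+1)\le2\pi_i$. By Cauchy--Schwarz,
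\[
\|\pi_{i-1}P^{(i)}_s-\pi_i\|_\tv\le3e^{-A/2}.
\]

Start from all plus, and in the $i$th time interval of length $s$ update only $x_1,\dots,x_i$. The sites that are not being updated are plus, so this process stays above $X^+$. At time $|\Lambda_R|s\le e^{7A/\lambda}$, its law is within $3|\Lambda_R|e^{-A/2}$ of $\pi^+_{\Lambda_R}$. By \eqref{eq:decay},
\[
\psi(e^{7A/\lambda})\le3|\Lambda_R|e^{-A/2}+Ce^{-cR}\le e^{-A/3}.
\]

Finally, $A=\lambda^J$ with $J=20d^3(d-1)$. Given $t$, let $\lambda$ be the largest power of two with $7\lambda^{J-1}\le\log t$. If $\log t\ge C_0(1+\beta)^{40d^4}$ with $C_0$ large, then $\lambda\ge\lambda_0\vee\beta^2$. Since $1/(J-1)>5\kappa$, we conclude that
\[
\Psi(t)\ge A/3\ge c(\log t)^{1+1/(J-1)}\ge(\log t)^{1+5\kappa}.
\]
The constant $C_0$ depends only on $d$ and $\lambda_0$, so it is bounded over large $\beta$.
\end{proof}

\begin{thebibliography}{99}\small
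\bibitem{vB} H. van Beijeren. Interface sharpness in the Ising system. \emph{Comm. Math. Phys.} 40, 1975.
\bibitem{BKMP} N. Berger, C. Kenyon, E. Mossel, and Y. Peres. Glauber dynamics on trees and hyperbolic graphs. \emph{Probab. Theory Related Fields} 131, 2005.
\bibitem{Bod} T. Bodineau. Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132, 2005.
\bibitem{CM} P. Caputo and F. Martinelli. Phase ordering after a deep quench: the stochastic Ising and hard core gas models on a tree. \emph{Probab. Theory Related Fields} 136, 2006.
\bibitem{DGR} H. Duminil-Copin, S. Goswami, and A. Raoufi. Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374, 2020. arXiv:1808.00439.
\bibitem{EEGP} A. El Alaoui, R. Eldan, R. Gheissari, and A. Piana. Fast relaxation of the random field Ising dynamics. arXiv preprint, 2023.
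\bibitem{EHMPS} H. G. Evertz, M. Hasenbusch, M. Marcu, K. Pinn, and S. Solomon. Stochastic cluster algorithms for discrete Gaussian (SOS) models. \emph{Phys. Lett. B} 254, 1991.
\bibitem{FSS} L. R. Fontes, R. H. Schonmann, and V. Sidoravicius. Stretched exponential fixation in stochastic Ising models at zero temperature. \emph{Comm. Math. Phys.} 228, 2002.
\bibitem{GaSt} A. Galanis and D. \v{S}tefankovi\v{c}. Low-temperature sampling via equilibrium disagreements. arXiv:2611.08416, 2026.
\bibitem{GG} S. Ganguly and R. Gheissari. Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180, 2026.
\bibitem{GhSi} R. Gheissari and A. Sinclair. Low-temperature Ising dynamics with random initializations. \emph{STOC}, 2022. arXiv:2106.11296.
\bibitem{GS} R. Gheissari and A. Sly. Rapid phase ordering of Ising dynamics on $\Z^2$. arXiv:2605.08052, 2026.
\bibitem{Gri} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
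\bibitem{GJ} H. Guo and M. Jerrum. Random cluster dynamics for the Ising model is rapidly mixing. \emph{Ann. Appl. Probab.} 28, 2018. arXiv:1605.00139.
\bibitem{HB} J. R. Heringa and H. W. J. Bl\"ote. Geometric cluster Monte Carlo simulation. \emph{Phys. Rev. E} 57, 1998.
\bibitem{LiSly} Z. Li and A. Sly. Improved rapid phase ordering for Ising and Potts dynamics on random regular graphs. arXiv:2610.27673, 2026.
\bibitem{Lig} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.
\bibitem{Pis} A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104, 1996.
\bibitem{Sug} N. Sugimine. A lower bound on the spectral gap of the 3-dimensional stochastic Ising models. \emph{J. Math. Kyoto Univ.} 42, 2002.
\bibitem{Ull} M. Ullrich. Swendsen--Wang is faster than single-bond dynamics. \emph{SIAM J. Discrete Math.} 28, 2014.
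\end{thebibliography}

\end{document}
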